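\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Decoupled Newton Descent]{Decoupled Newton Descent: Real Zeros Of Random Polynomial Systems Via Exact State Evolution}
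\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smale's 17th problem asks for a polynomial time algorithm that finds a zero of $d-1$ random homogeneous polynomials in $d$ variables. It has been solved over the complex numbers. Over the reals, the known polynomial time algorithms either discard order $\sqrt{d\log d}$ equations or need an equation of degree larger than $d^2$. We reduce both quantities to order $\log d$. This solves the real problem, with high probability and by a randomized algorithm, whenever the maximal degree is at least $\log d$. For all smaller degrees, including systems of quadrics, we obtain quasi-polynomial time. The algorithm, decoupled Newton descent (DND), removes the bias caused by evaluating one random system many times. Its corrected residuals and Jacobians are exactly Gaussian at every step, so a scalar state evolution controls the iteration all the way to a zero.
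\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a system $F=(F_1,\dots,F_n):\RR^d\to\RR^n$ of homogeneous polynomials of degrees $p_1,\dots,p_n$, drawn from the Kostlan--Shub--Smale ensemble
\begin{equation}\label{eq:model}
F_i(x)=\sum_{|\beta|=p_i}\binom{p_i}{\beta}^{1/2}a_{i,\beta}\,x^\beta,\qquad a_{i,\beta}\ \text{i.i.d.}\ \cN(0,1).
\end{equation}
The input has size $N=\sum_i\binom{d+p_i-1}{p_i}$, and we write $p_*=\max_ip_i$. The goal is an \emph{approximate zero}, that is, a unit vector from which Newton's method converges quadratically to a solution of $F(x)=0$. The critical case is the \emph{square} system $n=d-1$, whose zeros on the sphere are isolated.

Smale's 17th problem \cite{Smale} asks whether a square system can be solved in time polynomial in $N$. It is stated over $\mathbb C$, together with its more difficult analogue over $\RR$. The complex problem was solved by homotopy continuation \cite{BP,BC,Lairez}. Over $\RR$, zeros collide and disappear along a homotopy, and these methods do not apply. To our knowledge, the strongest real results are those of Montanari and Subag \cite{MS}. They find an approximate zero in polynomial time, with high probability, in two regimes:
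\begin{equation}\label{eq:prior}
n\le d-C\sqrt{d\log d}\ \text{ and }\ p_*\le d^2,\qquad\text{or}\qquad n=d-1\ \text{ and }\ p_*>d^2 .
\end{equation}

A descent method for a nearly square system is governed by the smallest singular values of its Jacobian. These are well understood at a fixed point of the sphere. An algorithm, however, uses $F$ to choose where $F$ is evaluated next, and a single such choice already distorts the Jacobian.

\begin{example}\label{ex:bias}
Take $n=d-2$ quadrics and a fixed unit vector $x_0$. Let $x_1\perp x_0$ be a unit vector with $DF(x_0)x_1=0$. Quadrics satisfy $DF(x)y=DF(y)x$, so
\[
DF(x_1)x_0=0 .
\]
If $\check F$ is an independent copy of $F$, then $D\check F(x_1)x_0$ has i.i.d.\ $\cN(0,2)$ entries. Reusing $F$ has erased an entire column of the Jacobian.
\end{example}

Lovig \cite{Lovig} treats the same difficulty in supervised learning. His \emph{decoupled descent} modifies gradient descent so that the effect of reusing the training set cancels. Every iterate then behaves as though it were evaluated on new data, and the algorithm can be designed from a low-dimensional recursion. We bring this principle to equation solving. \textbf{We correct Newton's method so that the residuals and Jacobians it works with are exactly Gaussian, in every dimension and at every step.}

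\begin{theorem}[Informal version of Theorems \ref{thm:under} and \ref{thm:square}]
Let $p_*\le d^2$. With probability tending to one as $d\to\infty$, a randomized algorithm finds a real approximate zero of $F$
\begin{enumerate}
\item after $O(\log d)$ evaluations of $F$ and $DF$, if $n\le d-C\log d$;
\item in time $N\cdot d^{O(\log d)}$, if $n=d-1$.
\end{enumerate}
\end{theorem}

Our contributions are the following.
\begin{itemize}
\item We introduce decoupled Newton descent (DND) and prove an exact Gaussian description of its iterates, valid for every pattern of degrees.
\item We reduce the number of missing equations in \eqref{eq:prior} from order $\sqrt{d\log d}$ to order $\log d$, with a running time of $O((N+d^3)\log d)$.
\item We draw three consequences for square systems.
\begin{itemize}
\item \textbf{Polynomial time} holds whenever $p_*\ge\log d$, in place of $p_*>d^2$.
\item \textbf{Almost linear time} $N^{1+o(1)}$ holds whenever $\log d\ll p_*\le d^2$.
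\item \textbf{Quasi-polynomial time} holds for all degrees.
\end{itemize}
\end{itemize}
We do not obtain polynomial time for square systems with $p_*=o(\log d)$, and that part of Smale's question remains open. Notation is collected in Appendix \ref{sec:notation}.

\section{The Fresh-System Identity And Its Algorithmic Consequences}\label{sec:identity}

\subsection{Correcting Newton's Method}

In this section $F$ has $m$ equations of degrees $p_i\ge2$ in $m+k$ variables. We work with $f_i=F_i/p_i$, which gives all equations tangential second derivatives of the same order. With $J=Df(x)$, the regularized Newton step of Levenberg and Marquardt \cite{Marquardt} is
\[
v=-J^\top(JJ^\top+\lambda)^{-1}f(x).
\]
Both $J$ and $f(x)$ remember the earlier iterates, and we correct both.

Fix step lengths $1=c_0>c_1>\cdots>0$, regularizers $\lambda_t>0$ and a damping constant $K$, all deterministic. Put $\rho_t=(1+c_t^2)^{-1/2}$. Let $\xi_{-1},\xi_0,\dots$ be independent standard Gaussian vectors in $\RR^{m+k}$, and start from $x_0=\xi_{-1}/|\xi_{-1}|$ and $r_{-1}=0$. Writing $P_t$ for the projection onto the orthogonal complement of $S_t=\operatorname{span}(x_0,\dots,x_t)$, we iterate
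\begin{equation}\label{eq:dnd}
\begin{gathered}
J_t=Df(x_t)P_t,\qquad \bar r_t=\diag(\rho_t^{p_i})\,r_{t-1},\qquad e_t=f(x_t)-\bar r_t,\\
w_t=-J_t^\top(J_tJ_t^\top+\lambda_t)^{-1}(e_t+\bar r_t/K),\qquad
\zeta_t=\lambda_t(J_t^\top J_t+\lambda_t)^{-1}P_t\xi_t,\\
v_t=w_t+\theta_t\zeta_t,\qquad r_t=f(x_t)+J_tv_t,\qquad x_{t+1}=\rho_{t+1}(x_t+v_t).
\end{gathered}
\end{equation}
Here $\theta_t>0$ is chosen so that $|v_t|=c_{t+1}$. Since $v_t\perp S_t$, each $x_t$ is a unit vector.

The projection $P_t$ deletes the biased columns seen in Example \ref{ex:bias}. Subtracting $\bar r_t$ removes the part of the residual that the past determines. The vector $\zeta_t$ is a random move in the \emph{soft} directions, those in which $J_t$ is small.

\subsection{The Fresh-System Identity}

The next statement plays the role of the train-test identity of \cite{Lovig}. It holds for any rule that chooses $v_t\perp S_t$ with $|v_t|=c_{t+1}$ from $\xi_{-1},\dots,\xi_t$ and the values of $f$ and $Df$ at $x_0,\dots,x_t$.

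\begin{proposition}\label{prop:fresh}
On an enlarged probability space there are a filtration $(\cG_t)_{t\ge-1}$, and adapted standard Gaussian vectors $g_t\in\RR^m$ and matrices $A_t\in\RR^{m\times(m+k)}$, with the following properties. The objects $x_t,P_t,\bar r_t$ are $\cG_{t-1}$-measurable, and $g_t,A_t,\xi_t,\cG_{t-1}$ are independent. Moreover,
\begin{equation}\label{eq:fresh}
e_t=\Sigma_tg_t,\qquad J_t=W_tP_t,
\end{equation}
where $\Sigma_t$ is a deterministic diagonal matrix with entries in $[0,c_t^2]$, $W_0=\diag(p_i^{-1/2})A_0$, and for $t\ge1$,
\begin{equation}\label{eq:OU}
W_t=\diag(\rho_t^{p_i-1})W_{t-1}+\diag(\tau_{t,i})A_t,\qquad \tau_{t,i}^2=\frac{1-\rho_t^{2p_i-2}}{p_i}.
\end{equation}
In particular, $W_t$ has independent entries, with law $\cN(0,1/p_i)$ in row $i$.
\end{proposition}

The proof is in Appendix \ref{sec:proofFresh}.

\subsection{Consequences For Descent}

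Three features of the identity drive the algorithm.
\begin{itemize}
\item \textbf{Known spectrum:} $J_t$ differs from the Gaussian matrix $W_t$ by rank at most $t+1$. After $O(\log d)$ steps, their counts of small singular values still agree up to $O(\log d)$.
\item \textbf{Fresh linearization error:} $e_t$ is independent of $J_t$. One Newton step removes all of it except a predictable share in the soft directions.
\item \textbf{Moving soft directions:} the matrix $A_t$ is independent of $\bar r_t$. A residual that could not be corrected at time $t-1$ becomes partly correctable at time $t$.
\end{itemize}

\section{Decoupled Newton Descent}

\noindent\textbf{Approximate Zeros And Cost.}
Newton's method on the sphere sends $x$ to $(x+v)/|x+v|$, where $v\perp x$ is the shortest solution of $F(x)+DF(x)v=0$. We call $x$ an \emph{approximate zero} if the iterates $x^0=x,x^1,\dots$ satisfy $|x^i-x^*|\le2^{1-2^i}|x^0-x^*|$ for some unit vector $x^*$ with $F(x^*)=0$. Real arithmetic operations, comparisons, square roots and standard Gaussian draws have unit cost. One evaluation of $F$ and $DF$ costs $O(N)$, by Horner's rule and \cite{BS}. A real system need not have a zero, so we follow \cite{MS} in asking for success with high probability.

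\begin{assumption}\label{as:main}
The system $F$ is drawn from \eqref{eq:model}, with $n\le d-1$ and $2\le p_i\le d^2$ for all $i$.
\end{assumption}

All constants below are absolute, and all limits as $d\to\infty$ are uniform in the degrees.

\medskip\noindent\textbf{The Schedule.}
Set $K=10^{10}$, $\gamma=1-10^{-15}$ and $c_t=\gamma^t$. Let $T=O(\log d)$ be the first time with $c_T\le d^{-17}$. Set $k=\lceil C_0\log d\rceil$ and $m=d-2k$, where $C_0$ is fixed in Appendix \ref{sec:notation}. If $n<m$, append independent random quadrics until there are $m$ equations. Define
\begin{equation}\label{eq:schedule}
j(c)=k+\sum_{i=1}^m\frac{p_ic^2}{1+p_ic^2},\qquad j_t=j(10c_t),\qquad \lambda_t=100c_t^2j_t,\qquad U_t=c_t^2\sqrt{j_t}.
\end{equation}
We will see that $j_t$ measures the number of soft directions at time $t$, and that $U_t$ bounds the order of the noise left in them.

\begin{definition}
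A \emph{run of DND} applies \eqref{eq:dnd}, for $0\le t<T$, to the restriction of $F_{\le m}=(F_1,\dots,F_m)$ to the first $m+k$ coordinates. It outputs $x_T$, whose remaining $k$ coordinates are zero. The run \emph{aborts} if $|w_t|>c_t/4$ or $|\zeta_t|<\sqrt{j_t}/20$ at some step.
\end{definition}

Unless the run aborts, $\theta_t$ is the unique positive root of a quadratic equation. For the analysis, we continue an aborted run with steps $v_t\perp S_t$ of length $c_{t+1}$ chosen by a fixed rule, so that Proposition \ref{prop:fresh} always applies.

\begin{remark}[Origins Of The Corrections]
In \cite{Lovig}, memory is cancelled by the Onsager terms of approximate message passing (AMP). The Gaussian conditioning behind those terms, and behind Proposition \ref{prop:fresh}, is due to Bolthausen \cite{Bolthausen} and Bayati and Montanari \cite{BM}. Orthogonal increments were introduced for spin glass optimization by Subag \cite{Subag} and Montanari \cite{Montanari}. Montanari and Subag \cite{MS1} applied these ideas to random equations with $n/d$ fixed. Our addition is a geometric schedule that carries the decoupling down to the smallest singular values of the Jacobian.
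\end{remark}

\subsection{Main Result: The State Evolution Of DND}

The main technical lemma bounds the residual by a deterministic scalar sequence.

\begin{lemma}\label{lem:SE}
Under Assumption \ref{as:main}, with probability $1-O(d^{-1})$ the run does not abort and, for all $0\le t<T$,
\begin{equation}\label{eq:SE}
|r_t|^2\le\Big(1-\frac{1}{5000K}\Big)|r_{t-1}|^2+3\cdot10^5\,U_t^2,\qquad |r_t|\le KU_{t+1}.
\end{equation}
\end{lemma}

\begin{remark}[Why Exactness Matters]
AMP has been analyzed over a growing number of iterations, for example in \cite{RV,CSX}. Such analyses give Gaussian approximations with error terms. We need to follow $O(\log d)$ singular directions, at residuals as small as $d^{-30}$. This is why we use corrections for which \eqref{eq:fresh} has no error term.
\end{remark}

The lemma is proved in Appendix \ref{sec:proofSE}. It leads to our first theorem.

\begin{theorem}\label{thm:under}
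Under Assumption \ref{as:main}, suppose $n\le d-2\lceil C_0\log d\rceil$. With probability $1-O(d^{-1/2})$, one run of DND outputs an approximate zero of $F$. The run costs $O((N+d^3)\log d)$ operations.
\end{theorem}

\noindent\textbf{Proof Sketch:}
About $j_t$ squared singular values of $J_t$ lie below $\lambda_t$. The Newton step therefore reduces $e_t$ to a remainder of size $O(U_t)$. The new part of the Jacobian moves a constant fraction of $\bar r_t$ out of the soft directions, so the damped step contracts $\bar r_t$ at a rate of order $1/K$. The remainder is nearly orthogonal to the old residual, so their squares add, which gives \eqref{eq:SE}. Finally, the $k$ unused variables supply independent columns that make the Jacobian at $x_T$ well conditioned. The full proof is in Appendix \ref{sec:proofUnder}.

\section{Algorithm Design For Square Systems}

Each step of DND gives up one direction, so one run cannot solve a square system. We hold out the last $2k-1$ equations and use them only to test the output. Let $\sigma_F(x)$ be the $n$-th largest singular value of $DF(x)(I-xx^\top)$. We call a unit vector $x$ \emph{accepted} if
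\begin{equation}\label{eq:accept}
|F(x)|\le2d^{-30},\qquad \sigma_F(x)\ge d^{-7}.
\end{equation}
This test costs $O(N+d^3)$ operations, using a Cholesky factorization. The algorithm performs $d^{64k+1}$ runs on the same system, with independent seeds $(\xi_t)$, and returns the first accepted output.

\begin{theorem}\label{thm:square}
Under Assumption \ref{as:main}, suppose $n=d-1$. With probability $1-o(1)$, this algorithm returns an approximate zero of $F$. It costs $N\cdot d^{O(\log d)}$ operations.
\end{theorem}

The held-out equations are independent of every run, so a given output nearly satisfies them with probability $d^{-O(k)}$. It remains to show that this average is also the typical behavior for a fixed system. We prove that independent runs give nearly orthogonal outputs and then apply the second moment method. The details are in Appendix \ref{sec:proofSquare}.

\section{Application To Smale's Problem Over The Reals}

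\begin{corollary}
Let $n=d-1$ and $p_i\ge2$ for all $i$. With probability $1-o(1)$ as $d\to\infty$, an approximate real zero of \eqref{eq:model} can be found in time
\begin{enumerate}
\item $N^{O(1)}$, if $\log d\le p_*\le d^2$;
\item $N^{1+o(1)}$, if $p_*\le d^2$ and $p_*/\log d\to\infty$;
\item $N^{O(\log N)}$, if $p_*\le d^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $q=\min(p_*,\lfloor\sqrt d\rfloor)$. Then $N\ge\binom{d+q-1}{q}\ge(d/q)^q\ge d^{q/2}$. The cost in Theorem \ref{thm:square} is therefore at most $N^{1+O(\log d/q)}$.
\end{proof}

The range $p_*>d^2$ is covered by \cite{MS}. Together, the two results solve the real problem in polynomial time for all $p_*\ge\log d$.

\section{Discussion And Conclusion}

We designed a Newton iteration for which repeated use of one random system has an exact Gaussian description. It solves all but $O(\log d)$ equations of a square system in $O(\log d)$ steps, and repetition handles the remaining equations.

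\medskip\noindent\textbf{Limitations.}
For square systems with $p_*=o(\log d)$, our bound is quasi-polynomial and not polynomial. The algorithms are randomized. They succeed with high probability, which is a different guarantee from the average running time bounds known over $\mathbb C$. The constants were chosen for ease of checking, and the results are asymptotic in $d$.

\medskip\noindent\textbf{Future Directions.}
\textbf{Reusing Old Directions:} a version of \eqref{eq:dnd} that freezes only its most recent directions might give polynomial time for all degrees. It would have to control the columns that $P_t$ now deletes. \textbf{Other Ensembles:} Proposition \ref{prop:fresh} relies on rotation invariance, and we do not know an analogue for sparse or discrete coefficients.

\appendix
\section{Deferred Theory}

\subsection{Notation And Standard Facts}\label{sec:notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $C$ for an absolute constant that may change between lines. We always assume that $d$ is large. For a matrix $M$, put
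\[
X_\lambda(M)=\tr\,\lambda(M^\top M+\lambda)^{-1}.
\]
Set $\epsilon=10^{-4}/K$. We choose $C_0$ so large that $k\ge1000(T+2)$ and that fact (G) below holds.

\begin{itemize}
\item[(G)] Let $g$ be standard Gaussian, and let $0\preceq Q\preceq I$ and $a$ be fixed. Each of the inequalities
\[
|g^\top Qg-\tr Q|\le\epsilon\max(\tr Q,k),\qquad |\langle a,g\rangle|\le\epsilon\sqrt k\,|a|
\]
fails with probability at most $d^{-3}$. This follows from Bernstein's inequality, using $\tr Q^2\le\tr Q$, and from the Gaussian tail bound \cite{Vershynin}.
\item[(I)] Perturbing $M$ by a matrix of rank $q$ changes the number of eigenvalues of $M^\top M$ below any level by at most $q$. Hence it changes $X_\lambda(M)$ by at most $q$.
\item[(S)] The least singular value of a standard Gaussian $q\times q$ matrix is below $s$ with probability at most $3s\sqrt q$ \cite{SST}.
\end{itemize}

From \eqref{eq:schedule} we have $k\le j(c)\le d$, and $j(sc)\ge s^2j(c)$ for $0<s\le1$. In particular, $U_{t+1}\ge\gamma^3U_t$.

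\subsection{The Proof Of Proposition \ref{prop:fresh}}\label{sec:proofFresh}

Give the homogeneous polynomials of degree $p$ the inner product for which the monomials $\binom p\beta^{1/2}x^\beta$ are orthonormal. This inner product is the same in every orthonormal coordinate system, and $F_i$ is a standard Gaussian vector for it.

For a subspace $S$, let $\cH(S)$ be the span of the monomials, in coordinates adapted to $S$, that have degree at most one in the coordinates of $S^\perp$. The projection of $F_i$ on $\cH(S)$ determines $F_i$ and $\nabla F_i$ at every point of $S$. Also, $\cH(S)$ increases with $S$.

Let $\cG_{-1}$ be generated by $\xi_{-1}$. Obtain $\cG_t$ from $\cG_{t-1}$ by adding $\xi_t$, the projections of all $F_i$ on $\cH(S_t)$, and the auxiliary variables introduced below at time $t$. Then $x_t,S_t,\bar r_t$ are $\cG_{t-1}$-measurable. At each time we reveal the projection of a Gaussian vector on a subspace determined by the past. By induction, conditionally on $\cG_{t-1}$, the projections of the $F_i$ on $\cH(S_{t-1})^\perp$ are independent standard Gaussian vectors.

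Fix $t\ge1$ and $i$, and abbreviate $p=p_i$, $c=c_t$, $\rho=\rho_t$. Choose a $\cG_{t-1}$-measurable orthonormal basis, adapted to $S_{t-1}\subset S_t$, whose first two vectors are $x_{t-1}$ and $v_{t-1}/c$. Let $y_1,y_2,\dots$ be the coordinates in this basis, so that $x_t=\rho(1,c,0,\dots,0)$. If $a_l$ is the normalized coefficient of $y_1^{p-l}y_2^l$, then
\[
F_i(x_t)=\rho^p\sum_{l=0}^p\binom pl^{1/2}c^la_l .
\]
The terms $l=0,1$ add up to $\rho^p(F_i(x_{t-1})+\langle\nabla F_i(x_{t-1}),v_{t-1}\rangle)=p\,\bar r_{t,i}$. The coefficients with $l\ge2$ belong to $\cH(S_{t-1})^\perp$. Their contribution is conditionally a centered Gaussian with variance
\[
\rho^{2p}\sum_{l\ge2}\binom plc^{2l}=\PP\Big(\mathrm{Bin}\Big(p,\frac{c^2}{1+c^2}\Big)\ge2\Big)\le p^2c^4 .
\]
Dividing by $p$ gives $e_t=\Sigma_tg_t$.

Next let $y_s$ be a coordinate of $S_t^\perp$, and let $a_{l,s}$ be the normalized coefficient of $y_1^{p-1-l}y_2^ly_s$. Then
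\[
\partial_sF_i(x_t)=\rho^{p-1}\sum_{l=0}^{p-1}\Big(p\binom{p-1}{l}\Big)^{1/2}c^la_{l,s}.
\]
The term $l=0$ is $\rho^{p-1}\partial_sF_i(x_{t-1})$. The other coefficients belong to $\cH(S_{t-1})^\perp$ and contribute variance $p(1-\rho^{2p-2})$. Different values of $s$ use different coefficients, and none of these occurs in $e_t$. Therefore
\[
J_t=\diag(\rho_t^{p_i-1})J_{t-1}P_t+\diag(\tau_{t,i})A_tP_t,
\]
where, given $\cG_{t-1}$, the matrix $A_tP_t$ is standard Gaussian on $S_t^\perp$ and independent of $g_t$. Define $A_t$ on $S_t$ using independent auxiliary Gaussians. The conditional law of $(g_t,A_t)$ is then standard Gaussian, so this pair is independent of $\cG_{t-1}$.

At $t=0$, the value $f_i(x_0)$ has variance $p_i^{-2}\le c_0^4$. It is independent of the tangential derivatives, which are i.i.d.\ $\cN(0,1/p_i)$. We complete $A_0$ in the same way. Now $J_t=W_tP_t$ follows by induction. The law of $W_t$ follows from \eqref{eq:OU}, since $\rho_t^{2p_i-2}/p_i+\tau_{t,i}^2=1/p_i$. \qed

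\subsection{Counting Soft Directions}

The following argument uses the self-consistent equation familiar from local laws at the hard edge; compare \cite{CMS}.

\begin{lemma}\label{lem:edge}
Let $W\in\RR^{m\times(m+k)}$ have independent entries, with law $\cN(0,1/p_i)$ in row $i$. Fix $c>0$ and put $\lambda=c^2j(c)$. With probability at least $1-d^{-2}$,
\[
j(c)/2\le X_\lambda(W)\le2j(c).
\]
\end{lemma}

\begin{proof}
Write $X=X_\lambda(W)$. Let $b_i$ be row $i$ of $W$, let $W_{-i}$ be the matrix with this row set to zero, and put $q_i=b_i^\top(W_{-i}^\top W_{-i}+\lambda)^{-1}b_i$. The Sherman--Morrison formula gives $m+k-X=\sum_iq_i/(1+q_i)$, that is,
\begin{equation}\label{eq:selfcon}
X=k+\sum_{i=1}^m\frac1{1+q_i}.
\end{equation}
We have $X\ge k$ and $|X_\lambda(W_{-i})-X|\le1$. Apply (G) to each row, conditionally on the others. With probability at least $1-d^{-2}$, we get $X/2\le\lambda p_iq_i\le2X$ for all $i$.

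If $X>2j(c)$, then $q_i>1/(p_ic^2)$ for all $i$, and \eqref{eq:selfcon} gives $X<j(c)$. If $X<j(c)/2$, then $q_i<1/(p_ic^2)$ for all $i$, and \eqref{eq:selfcon} gives $X>j(c)$. Both cases are contradictory.
\end{proof}

\begin{lemma}\label{lem:traces}
Fix $t<T$, and write $J=J_t$, $j=j_t$, $\lambda=\lambda_t$ and $H_B=\lambda(B^\top B+\lambda)^{-1}P_t$. With probability at least $1-2d^{-2}$,
\[
\tr\,\lambda(JJ^\top+\lambda)^{-1}\le3j,\qquad \tr H_J^2\ge j/300,\qquad j/4\le\tr H_B\le3j .
\]
The last bound holds simultaneously for all $B=\Pi J$, where $\Pi$ is an orthogonal projection of corank at most one.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:edge} to $W_t$ at $c=10c_t$ and at $c=10c_t/4$. Let $j'$ and $\lambda'$ be the parameters of the second application. Then $j'\ge j/16$ and $\lambda'/\lambda=j'/(16j)$.

Each $B$ vanishes on $S_t$. Hence $0\preceq H_B\preceq I$ and $\tr H_B=X_\lambda(B)-(t+1)$. Also $B-W_t$ has rank at most $t+2\le j/1000$, and $\tr\,\lambda(JJ^\top+\lambda)^{-1}=X_\lambda(J)-k$. The first and third bounds now follow from (I).

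Let $L$ be the number of eigenvalues of $W_t^\top W_t$ that are at most $\lambda$. For $s>\lambda$ we have $\lambda'/(s+\lamb da')\le2\lambda'/(s+\lambda)$. Therefore
\[
j'/2\le X_{\lambda'}(W_t)\le L+\frac{2\lambda'}{\lambda}X_\lambda(W_t)\le L+j'/4,
\]
and $L\ge j/64$. By (I), at least $L-2(t+1)$ eigenvalues of $H_J$ are at least $1/2$. So $\tr H_J^2\ge(j/64-j/500)/4\ge j/300$.
\end{proof}

\subsection{The Proof Of Lemma \ref{lem:SE}}\label{sec:proofSE}

We use induction on $t$, with hypothesis $|r_{t-1}|\le KU_t$. This holds at $t=0$. We show that, outside an event of probability $O(d^{-2})$, the hypothesis implies that step $t$ does not abort and satisfies \eqref{eq:SE}. A union bound over $t<T$ then proves the lemma.

Drop the index $t$, and assume the conclusions of Lemma \ref{lem:traces}. Put
\[
E=JJ^\top(JJ^\top+\lambda)^{-1},\qquad H=H_J,\qquad h=(I-E/K)\bar r .
\]
Then $0\preceq E\preceq I$, $\zeta=H\xi$ and $|h|\le|\bar r|\le KU$. If the step does not abort, \eqref{eq:dnd} gives
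\begin{equation}\label{eq:split}
r_t=h+(I-E)e+\theta J\zeta .
\end{equation}
By Proposition \ref{prop:fresh}, $e$ and $\xi$ are independent of $(J,P_t,\bar r)$.

\medskip\noindent\textbf{Step 1: The run does not abort.}
By (G) and the bound $\tr(I-E)\le3j$,
\begin{equation}\label{eq:noise}
|(I-E)e|^2\le e^\top(I-E)e\le4c^4j=4U^2 .
\end{equation}
It follows that $|J^\top(JJ^\top+\lambda)^{-1}e|^2\le4U^2/\lambda=c^2/25$. Since $\|J^\top(JJ^\top+\lambda)^{-1}\|\le1/(2\sqrt\lambda)$, the term $\bar r/K$ contributes at most $U/(2\sqrt\lambda)=c/20$ to $|w|$. Hence $|w|\le c/4$.

By (G) and $\tr H^2\ge j/300$, we also have $|\zeta|^2\ge j/400$. So the step does not abort. Moreover, $\theta|\zeta|\le5c/4$, which gives $\theta\le25c/\sqrt j$.

\medskip\noindent\textbf{Step 2: The new terms add in square.}
We have $HJ^\top JH\preceq\lambda H$, so (G) gives $|J\zeta|^2\le4\lambda j$. Thus $\theta|J\zeta|\le500U$. Using (G) again, together with $k\le j$ and $\|HJ^\top\|\le\sqrt\lambda/2$,
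\[
|\langle h,(I-E)e\rangle|\le\epsilon\sqrt k\,c^2|h|\le\epsilon KU^2,\qquad
\theta|\langle h,J\zeta\rangle|\le\theta\epsilon\sqrt k\,\frac{\sqrt\lambda}{2}|h|\le125\epsilon KU^2 .
\]
As $\epsilon K=10^{-4}$, expanding \eqref{eq:split} and using \eqref{eq:noise} yields
\begin{equation}\label{eq:add}
|r_t|^2\le|h|^2+(502^2+1)U^2\le|h|^2+3\cdot10^5U^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: The old residual contracts.}
At $t=0$ we have $h=0$, so let $t\ge1$. Call equation $i$ \emph{active} if $p_ic^2\le1$. Bernoulli's inequality gives
\[
\tau_{t,i}^2\ge\frac{(p_i-1)c^2}{2p_i}\ge\frac{c^2}4\quad\text{for active }i,\qquad
\rho^{2p_i}\le\frac1{1+p_ic^2}\le\frac12\quad\text{for inactive }i .
\]
Write $\bar r=y+z$, where $y$ is supported on the active equations and $z$ on the others. Then
\begin{equation}\label{eq:yz}
|y|^2+2|z|^2\le|r_{t-1}|^2 .
\end{equation}

We claim that $y^\top Ey\ge\delta|y|^2$ with $\delta=1/2500$. Suppose $y\ne0$, and set
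\[
\hat y=y/|y|,\qquad B=(I-\hat y\hat y^\top)J,\qquad a=J^\top\hat y .
\]
The vector $\hat y$ is $\cG_{t-1}$-measurable. By \eqref{eq:OU}, given $\cG_{t-1}$, the columns of $J$ in an orthonormal basis of $S_t^\perp$ are independent Gaussians with covariance $\diag(\tau_{t,i}^2)$. Conditionally on $\cG_{t-1}$ and $B$, the vector $a$ is therefore Gaussian on $S_t^\perp$, with some mean and with covariance
\[
\Big(\sum_i\hat y_i^2/\tau_{t,i}^2\Big)^{-1}P_t\succeq\frac{c^2}4P_t .
\]
By Anderson's inequality \cite{Anderson}, removing the mean can only increase the probability that $a$ lies in a given symmetric convex set. So (G) and $\tr H_B\ge j/4$ give $a^\top H_Ba\ge c^2j/20=\lambda/2000$. The Schur complement formula now yields
\[
\hat y^\top(I-E)\hat y=\frac1{1+a^\top(B^\top B+\lambda)^{-1}a}\le\frac{2000}{2001}\le1-\delta,
\]
which proves the claim.

Since $E^2\preceq E$ and $\bar r^\top E\bar r\ge\frac12y^\top Ey-|z|^2$, we obtain from \eqref{eq:yz} that
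\[
|h|^2\le|\bar r|^2-\frac{\bar r^\top E\bar r}{K}
\le\Big(1-\frac\delta{2K}\Big)|y|^2+\Big(1+\frac1K\Big)|z|^2
\le\Big(1-\frac\delta{2K}\Big)|r_{t-1}|^2 .
\]
Together with \eqref{eq:add}, this is the first inequality in \eqref{eq:SE}. Substituting $|r_{t-1}|\le KU$ and $K=10^{10}$ gives
\[
|r_t|^2\le(1-2\cdot10^{-14}+3\cdot10^{-15})K^2U^2\le\gamma^6K^2U^2\le K^2U_{t+1}^2 ,
\]
which closes the induction. \qed

\subsection{Certifying A Zero And The Proof Of Theorem \ref{thm:under}}\label{sec:proofUnder}

\begin{lemma}\label{lem:regular}
Under Assumption \ref{as:main}, the following hold with probability at least $1-e^{-d}$.
\begin{enumerate}
\item The first three derivatives of $F$ have operator norm at most $d^8$ on the unit ball.
\item On the unit sphere, the maps $x\mapsto f(x)$ and $x\mapsto Df(x)(I-xx^\top)$ have norm and Lipschitz constant at most $C\sqrt{d\log d}$.
\end{enumerate}
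\end{lemma}

\begin{proof}
A symmetric multilinear form on Euclidean space has the same norm as its homogeneous polynomial \cite{Banach}. Thus $\|D^sF_i(x)\|\le p_i^s\|F_i\|_\infty$ for $|x|\le1$, where $\|F_i\|_\infty$ is the maximum of $|F_i|$ on the sphere. In particular, $\|F_i\|_\infty$ is at most twice the maximum over a $1/(2p_i)$-net, which can be chosen with at most $(5p_i)^d$ points. A union bound gives $\max_i\|F_i\|_\infty\le C\sqrt{d\log d}$ with probability at least $1-e^{-2d}$. Since $p_i\le d^2$, this proves (1).

Fix unit vectors $x,u,v$ with $u,v\perp x$. Each of the vectors $f(x)$, $Df(x)x$, $Df(x)u$ and $D^2f(x)[u,v]$ has independent centered Gaussian entries of variance at most $2$. Take a union bound over a $d^{-9}$-net of such triples, which has $d^{O(d)}$ points, and extend from the net using (1). This bounds all four norms by $C\sqrt{d\log d}$, uniformly. The derivative of $Df(x)(I-xx^\top)$ in the direction $u$, applied to a vector $z$, is
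\[
D^2f(x)[u,(I-xx^\top)z]-\langle x,z\rangle Df(x)u-\langle u,z\rangle Df(x)x .
\]
This proves (2).
\end{proof}

\begin{lemma}\label{lem:newton}
If Lemma \ref{lem:regular}(1) holds, every accepted point is an approximate zero.
\end{lemma}

\begin{proof}
For $v\perp x$ and $x'=(x+v)/|x+v|$, we have $|x'-x|\le|v|$ and $|x'-x-v|\le|v|^2/2$. So a Newton step $v$ leaves $|F(x')|\le d^8|v|^2$.

Let $u_i$ be the successive Newton steps from an accepted point. Then $|u_0|\le2d^{-23}$, and $|u_{i+1}|\le d^{16}|u_i|^2$ as long as $\sigma_F(x^{i+1})\ge d^{-7}/2$. The function $\sigma_F$ is $3d^8$-Lipschitz, and the steps have total length at most $4d^{-23}$. By induction, the condition on $\sigma_F$ always holds and $|u_i|\le d^{-6(2^i-1)}|u_0|$. The iterates thus converge to a zero $x^*$, with $|x^i-x^*|\le2d^{-6(2^i-1)}|u_0|$ and $|x^0-x^*|\ge|u_0|/2$.
\end{proof}

\begin{lemma}\label{lem:lift}
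Let $V\subset\RR^q$ have dimension $\ell$, where $q\le d$. Suppose $|Mv|\ge\sigma\dist(v,V)$ for all $v$, where $\sigma\le1$. Let $Z$ be an independent standard Gaussian $\ell\times q$ matrix. With probability $1-O(d^{-1/2})$, every unit vector $v$ satisfies
\[
\max(|Mv|,|Zv|)\ge\sigma/(4d^2).
\]
\end{lemma}

\begin{proof}
With the stated probability, $\|Z\|\le d$ and, by (S), $|Zv|\ge|v|/d$ for all $v\in V$. If a unit vector $v$ has $\dist(v,V)\ge1/(4d^2)$, use the bound on $M$. Otherwise $|Zv|\ge1/(2d)-1/(4d)$.
\end{proof}

Call a run \emph{good} if it does not abort, $|F_{\le m}(x_T)|\le d^{-30}$ and $\sigma_{F_{\le m}}(x_T)\ge d^{-4}$.

\begin{proposition}\label{prop:good}
A run is good with probability $1-O(d^{-1/2})$.
\end{proposition}

\begin{proof}
On the event of Lemma \ref{lem:SE}, if also $|g_T|\le2\sqrt d$, then
\[
|F_{\le m}(x_T)|\le d^2(|r_{T-1}|+|e_T|)\le d^2(K+2)\sqrt d\,c_T^2\le d^{-30}.
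\]

For the singular value, divide row $i$ of $DF_{\le m}(x_T)$ by $\sqrt{p_i}$. This can only decrease singular values. By Proposition \ref{prop:fresh}, the resulting matrix agrees on the range of $P_T$ with the standard Gaussian $m\times(m+k)$ matrix $Z_0=\diag(\sqrt{p_i})W_T$.

On the $k$ unused coordinates it equals a standard Gaussian $m\times k$ matrix $Z$ that is independent of the run. Indeed, these derivatives involve only monomials of degree exactly one in the unused coordinates, and the run does not depend on those monomials.

By (S), all $m$ singular values of $Z_0$ are at least $1/d$, with probability $1-O(d^{-1/2})$. By (I), at most $T+1\le k$ singular values of $Z_0P_T$ are then below $1/d$. Apply Lemma \ref{lem:lift} to $M=(Z_0P_T)^\top$ and $Z^\top$, with $\sigma=1/d$ and with $V$ spanned by the $k$ lowest singular vectors. The matrix $[Z_0P_T,\,Z]$ then has $m$-th singular value at least $1/(4d^3)\ge d^{-4}$. The range of $P_T$ and the unused coordinates are orthogonal subspaces of $x_T^\perp$, so this completes the proof.
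\end{proof}

\begin{proof}[Proof Of Theorem \ref{thm:under}]
Deleting the appended equations does not increase the residual or decrease the least singular value. So the output of a good run is accepted for $F$. By Lemmas \ref{lem:regular} and \ref{lem:newton} and Proposition \ref{prop:good}, it is an approximate zero with probability $1-O(d^{-1/2})$. Each of the $T$ steps uses one evaluation of $F$ and $DF$ and $O(d^3)$ further operations.
\end{proof}

\subsection{Independent Runs And The Proof Of Theorem \ref{thm:square}}\label{sec:proofSquare}

Write $\xi=(\xi_{-1},\dots,\xi_{T-1})$ for the seed of a run.

\begin{lemma}\label{lem:spread}
Fix a system $F_{\le m}$ satisfying Lemma \ref{lem:regular}(2), and a unit vector $y$. Then
\[
\PP_\xi\big(\text{the run does not abort and }|\langle x_T,y\rangle|\ge1/\log d\big)\le e^{-\sqrt d}.
\]
\end{lemma}

\begin{proof}
Let $T_0=O(\log\log d)$ be the first time with $c_{T_0}\le(\log d)^{-2}$. Then
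\[
|x_T-x_{T_0}|\le\sum_{t>T_0}c_t\le\frac1{2\log d}.
\]
Let $\Omega$ be the set of seeds for which the run does not abort and $\sqrt d/2\le|\xi_t|\le2\sqrt d$ for all $t$. These norm conditions fail with probability at most $e^{-d/C}$.

We claim that $\xi\mapsto x_{T_0}$ is $d^{-1/2+o(1)}$-Lipschitz on $\Omega$. Express \eqref{eq:dnd} in terms of the normalized quantities
\[
x_t,\quad P_t,\quad J_t/\sqrt d,\quad f(x_t)/\sqrt d,\quad r_t/\sqrt d,\quad \xi_t/\sqrt d,\quad \lambda_t/d .
\]
On $\Omega$, all of them have norm at most $C\sqrt{\log d}$. For $t<T_0$ we have $j_t\ge mc_t^2/2$. So the numbers $c_{t+1}$, $\lambda_t/d$ and $|\zeta_t|/\sqrt d$ are at least $(\log d)^{-C}$. With $\hat\zeta_t=\zeta_t/|\zeta_t|$, the step and the next projection are
\[
v_t=w_t+\Big(\sqrt{\langle w_t,\hat\zeta_t\rangle^2+c_{t+1}^2-|w_t|^2}-\langle w_t,\hat\zeta_t\rangle\Big)\hat\zeta_t,
\qquad P_{t+1}=P_t-\frac{v_tv_t^\top}{c_{t+1}^2},
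\]
and the radicand is at least $c_{t+1}^2/2$.

One step is therefore a composition of boundedly many operations. These are the maps in Lemma \ref{lem:regular}(2), sums, products, normalizations, and inverses or square roots of quantities bounded below by $(\log d)^{-C}$. For any two seeds in $\Omega$, each operation enlarges differences by a factor of at most $(\log d)^C$. Since $(\log d)^{CT_0}=d^{o(1)}$, the claim follows.

Replacing $\xi$ by $-\xi$ changes the signs of $x_t,w_t,\zeta_t$, and multiplies $f_i(x_t)$ and $r_{t,i}$ by $(-1)^{p_i}$. So $\Omega$ is symmetric, and $\langle x_{T_0},y\rangle$ is an odd function on it. Extend this function to all seeds with the same Lipschitz constant, and take the odd part of the extension. The result has mean zero and agrees with the original function on $\Omega$. Gaussian concentration \cite{Vershynin} gives
\[
\PP\big(\xi\in\Omega,\ |\langle x_{T_0},y\rangle|\ge1/(2\log d)\big)\le2\exp(-d^{1-o(1)}),
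\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof Of Theorem \ref{thm:square}]
By Lemma \ref{lem:regular}, Proposition \ref{prop:good} and Markov's inequality, the following holds with probability $1-o(1)$ over $F_{\le m}$: the system satisfies Lemma \ref{lem:regular}(2), and a run on it is good with probability at least $1/2$. Fix such a system. Let $\nu$ be the law of $x_T$ conditional on the run being good.

The remaining $\ell=2k-1$ equations are independent of $\nu$. Define
\[
\mathcal Z=\{x:|F_i(x)|\le d^{-31}\text{ for all }i>m\},\qquad Y=\nu(\mathcal Z).
\]
Each $F_i(x)$ is standard Gaussian on the sphere, so
\[
\EE Y=\alpha:=\PP\big(|\cN(0,1)|\le d^{-31}\big)^\ell\ge d^{-32\ell}.
\]

Draw $x,x'$ independently from $\nu$. By Lemma \ref{lem:spread}, $|\langle x,x'\rangle|\le1/\log d$ except with probability $2e^{-\sqrt d}$. For such a pair, the correlation $\langle x,x'\rangle^{p_i}$ between $F_i(x)$ and $F_i(x')$ is at most $(\log d)^{-2}$ in absolute value. Bounding the bivariate Gaussian density by its maximum, we get
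\[
\PP(x,x'\in\mathcal Z)\le\alpha^2\left(\frac{\exp(d^{-62})}{\sqrt{1-(\log d)^{-4}}}\right)^{\ell}=(1+o(1))\alpha^2 .
\]
Since $\alpha^2\ge e^{-C\log^2d}$, it follows that
\[
\EE Y^2\le(1+o(1))\alpha^2+2e^{-\sqrt d}=(1+o(1))\alpha^2 .
\]
By Chebyshev's inequality, $Y\ge\alpha/2$ with probability $1-o(1)$.

Now fix the output $x$ of a good run. The tangential gradients at $x$ of the remaining equations have independent $\cN(0,p_i)$ entries, and they are independent of the values $F_i(x)$. Let $M$ be the restriction of $DF_{\le m}(x)$ to $x^\perp$. Its kernel $V$ has dimension $d-1-m=\ell$. Lemma \ref{lem:lift}, with $\sigma=d^{-4}$, shows that $\sigma_F(x)\ge d^{-7}$ with probability $1-O(d^{-1/2})$, even conditionally on $x\in\mathcal Z$. Hence
\[
\EE\,\nu\big(\{x\in\mathcal Z:\sigma_F(x)<d^{-7}\}\big)=O(d^{-1/2})\,\alpha .
\]
By Markov's inequality, this mass is at most $\alpha/4$ with probability $1-o(1)$.

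A good output in $\mathcal Z$ satisfies $|F(x)|\le d^{-30}+\sqrt\ell\,d^{-31}\le2d^{-30}$. So, with probability $1-o(1)$ over $F$, each run is accepted with probability at least $\alpha/8\ge d^{-64k}$. For such a system, all $d^{64k+1}$ runs fail with probability at most $e^{-d}$. By Lemmas \ref{lem:regular} and \ref{lem:newton}, the returned point is an approximate zero with probability $1-o(1)$. The total cost is $d^{64k+1}\cdot O((N+d^3)\log d)=N\cdot d^{O(\log d)}$.
\end{proof}

\end{document}
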